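\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\rP}{\mathrm P}
\newcommand{\rE}{\mathrm E}
\newcommand{\T}{\mathrm T}
\newcommand{\sn}{\mathfrak s_n}
\newcommand{\kE}{\mathcal E}
\newcommand{\kH}{\mathcal H^{d-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dA}{\mathrm d_A}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}

\begin{document}
\title[A large deviation principle for the frog model]{A large deviation principle for the growth of the frog model on $\Z^d$ with $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_n$ record the arrival times of the frog model on $\Z^d$, $d\ge2$, up to time $n$, with space and time divided by $n$. When the numbers of frogs per site are Poisson with mean $\lambda$, we prove a full large deviation principle for $f_n$ in $L^1$ at speed $n^{d-1/2}$. The rate function is explicit. It equals
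\[
\lambda\sqrt{\frac{2}{\pi d}}\int_{J_f}\sqrt{f^+-f^-}\,d\kH
\]
on special functions of bounded variation that obey the eikonal inequality of the time constant and the speed limit of the frogs, and it is infinite otherwise. Thus a macroscopic front is delayed by stopping it on walls, and a wall costs its Euclidean area times the square root of its lifetime. For one frog per site, we prove the same upper bound and show that the speed is again correct. The proof combines an energy inequality on a sparse set of targets, a multiscale estimate, and a counting argument in which all frogs follow one trajectory.
\end{abstract}

\maketitle

\section{Introduction}

A flame crossing a solid fuel, or a rumor passing through a population, can be modelled by the reaction $X+Y\to2X$ between random walkers. The frog model is the case where the $Y$-particles rest until they are converted. Its typical behavior is described by the shape theorem of Alves, Machado and Popov \cite{AMP}, extended to random initial configurations in \cite{AMPR}: the infected region grows linearly and, once rescaled, approaches a deterministic convex set. See \cite{RS} for continuous time and \cite{KS,DS} for moving $Y$-particles.

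We ask how improbable every other macroscopic evolution is. In one dimension, B\'erard and Ram\'irez \cite{BR} discovered that slowdowns have a stretched exponential cost. Can, Kubota and Nakajima \cite{CKN1} then proved that a delay of $\xi n$ has probability $\exp(-(r_*+o(1))\sqrt{\xi n})$ for a constant $r_*$. For $d\ge2$, Kubota \cite{Kub} gave stretched exponential bounds, and the recent paper \cite{CKN2} found the exact cost of delaying the arrival at one given site. That cost has order $n/\log n$ for $d=2$ and order $n$ for $d\ge3$. It is attained by keeping the nearby frogs off the target, while the front itself passes on time.

These results leave open the cost of holding back or deforming a macroscopic front when $d\ge2$, and even its order of magnitude. We show that the order is $n^{d-1/2}$, and we prove a large deviation principle for the entire growth process with an explicit rate function.

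\subsection{Model and main result}

Let $d\ge2$, and place $\eta(x)$ frogs at each $x\in\Z^d$. In the \emph{Poisson configuration}, the $\eta(x)$ are independent Poisson variables with mean $\lambda>0$. In the \emph{one-frog configuration}, $\eta\equiv1$ and we put $\lambda=1$. A site is \emph{occupied} if $\eta(x)\ge1$. Each frog has its own independent discrete time simple random walk, which it starts to follow when it is woken.

Let $t(x,y)\in[0,\infty]$ be the least number of steps in which a frog from $x$ reaches $y$. A \emph{chain} is a sequence of sites $x_0,\dots,x_m$ with $m\ge0$, and its duration is $\sum_it(x_{i-1},x_i)$. The first passage time $\T(x,y)$ is the least duration of a chain from $x$ to $y$. By \cite{AMP,AMPR}, there is a norm $\mu\ge|\cdot|_1$, invariant under the lattice symmetries, such that $\T(0,nx)/n\to\mu(x)$ almost surely on $\{\eta(0)\ge1\}$.

The \emph{source} $A\subset\R^d$ is either $\{0\}$ or a compact convex set with $0$ in its interior. We wake all frogs of $A_n:=nA\cap\Z^d$ at time zero, and set
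\[
\T(A_n,x):=\min_{y\in A_n}\T(y,x),\qquad
\tau_n(x):=\T(A_n,x)\wedge n,\qquad
f_n(u):=\frac{\tau_n(\lfloor nu\rfloor)}n .
\]
The function $f_n$ encodes the infected set at all times before $n$. It belongs to the space $\mathcal X$ of functions $f:\R^d\to[0,1]$ with $1-f\in L^1$, which we equip with the distance $\|f-g\|_1$.

If $1-f\in BV(\R^d)$, its distributional derivative splits into three parts:
\[
Df=\nabla f\,du+D^cf+[f]\,\nu_f\,\kH|_{J_f}.
\]
Here $D^cf$ is the Cantor part, $J_f$ is the jump set, $\nu_f$ is its normal, and $[f]=f^+-f^->0$ is the size of the jump. One writes $1-f\in SBV$ if $D^cf=0$; see \cite{AFP}. Let $\dA$ be the $\ell^1$-distance to $A$. We call $f\in\mathcal X$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $1-f\in SBV(\R^d)$;
\item[(A2)] almost everywhere, $\nabla f\cdot z\le\mu(z)$ for all $z\in\R^d$;
\item[(A3)] $f=0$ almost everywhere on $A$, and $f\ge\dA\wedge1$ almost everywhere.
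\end{itemize}
Define $\sn:=n^{d-1/2}$, $\sigma:=\lambda\sqrt{2/(\pi d)}$, and
\[
I(f):=\begin{cases}\displaystyle\sigma\int_{J_f}\sqrt{[f]}\,d\kH&\text{if $f$ is admissible},\\[2mm]\infty&\text{otherwise}.\end{cases}
\]

\begin{theo}\label{main}
Let $d\ge2$.
\begin{itemize}
\item[(i)] For both configurations and every closed set $F\subset\mathcal X$,
\[\limsup_{n\to\infty}\frac1{\sn}\log\pp(f_n\in F)\le-\inf_FI.\]
\item[(ii)] For the Poisson configuration and every open set $G\subset\mathcal X$,
\[\liminf_{n\to\infty}\frac1{\sn}\log\pp(f_n\in G)\ge-\inf_GI.\]
Moreover, the sets $\{I\le K\}$, $K<\infty$, are compact.
\end{itemize}
\end{theo}

The law of the initial configuration and the dimension enter the cost of a wall only through $\sigma$. The time constant $\mu$, which is not known explicitly, appears only in the constraint (A2).

As an application, we obtain the upper tail of a passage time between macroscopic sets. Let $\mu_1:=\mu(\mathbf e_1)$, and let $Z$ be a standard normal variable.

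\begin{theo}\label{box}
Let $d\ge2$, $0<a<a'$, $\xi>0$ and $A=[-a,a]^d$, so that $\Per(A)=2d(2a)^{d-1}$. Put
\[
\Theta_n:=\min_{|y|_\infty\ge a'n}\T(A_n,y),\qquad
r_n:=\frac{-1}{\sn}\log\pp\bigl(\Theta_n\ge(\mu_1(a'-a)+\xi)n\bigr).
\]
For the Poisson configuration, $r_n\to\sigma\sqrt\xi\,\Per(A)$. For the one-frog configuration, every limit point of $r_n/(\sqrt{\xi/d}\,\Per(A))$ lies between
\[
\sqrt{2/\pi}\approx0.80\qquad\text{and}\qquad\mathfrak r:=-\int_0^\infty\log\pp(|Z|\le z)\,dz\approx1.46 .
\]
\end{theo}

Here $\mu_1(a'-a)n$ is the typical value of $\Theta_n$.

\subsection{Discussion and related results}

\subsubsection{Relation with the point-to-point upper tail}
The mechanism found in \cite{CKN2} makes a hole around the target that is invisible on the scale $n$. Theorem~\ref{main} gives the cost of a visible hole. Take $A=\{0\}$ and a convex body $B\subset\{\mu<1-\xi\}$. The function $(\mu+\xi\mathbf 1_B)\wedge1$ describes normal growth, except that $nB$ is infected $\xi n$ steps late. Its rate is $\sigma\sqrt\xi\,\Per(B)$. Among such regions of a given volume, Euclidean balls have the least rate, whatever the limit shape is.

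The exponent has a simple explanation. To stop the front on a surface for a time $\xi n$, one must control the frogs within distance $\sqrt{\xi n}$ of it. In one dimension this is the mechanism of \cite{CKN1}. The difficulty for $d\ge2$ is to show that nothing is cheaper. The wall might be rough or porous, it might move, or it might be replaced by many small delays on all scales.

\subsubsection{Main ingredients of the proof}
A frog woken at $x$ cannot visit $y$ before the arrival time at $y$. Summing over $x$ the probability that an independent walk would break this rule defines an energy of $\tau_n$, modelled on the Brownian energy of \cite{CKN1}. There are far too many possible functions $\tau_n$ for a union bound. We therefore enforce the rule only on a sparse random set of targets. This has small entropy, and it still detects the walks that break the rule for a long time.

Applied on all scales, this inequality shows that small delays cannot add up to a macroscopic one. To find the constant $\sigma$, we let all frogs follow the same trajectory. Frogs that obey the rule then never share a site, so a conservation law forces a definite number of them to break it. This argument needs no information on the shape or the motion of the wall.

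\subsubsection{On what is not proved}
For the one-frog configuration we do not obtain the exact constant, nor the lower bound of Theorem~\ref{main}(ii). Forbidding a set of trajectories of probability $p$ at one site costs $-\log(1-p)$ there instead of $\lambda p$, and the counting argument is sharp only for the linear cost. Also, $I$ vanishes on all admissible functions without jumps. Such deviations, which include the lower tail, live on a smaller scale and are not treated here.

\subsubsection{Related results}
In first-passage percolation with bounded weights, the upper tail has speed $n^d$ \cite{Kes}. Basu, Ganguly and Sly \cite{BGS} proved that its rate function exists, and Verges \cite{V1,V2} obtained large deviation principles for the random metric. Those rate functions are not explicit. The covering of a jump set by small balls is the usual scheme for large deviations of surface order \cite{Cerf}. Truncated differences were used by Gobbino \cite{Gob} to approximate the Mumford--Shah functional. Our counting argument is close in spirit to the Pascal principle \cite{MOBC} and to the isoperimetric inequality for the Wiener sausage \cite{PS}.

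\subsection{Organization of the paper and notation}
Section~\ref{sec:pre} states three key propositions and the results that we quote. Section~\ref{sec:low} proves the lower bound. Section~\ref{sec:up} derives the upper bound and Theorem~\ref{box} from the key propositions, which are proved in Sections~\ref{sec:en}--\ref{sec:jump}.

\medskip\noindent\textbf{Notation.}
We write $|\cdot|$ for the Euclidean norm, for cardinality and for volume. Let $\Lambda(x,r):=\{y\in\Z^d:|y-x|_\infty\le r\}$, and let $\omega_{d-1}$ be the volume of the unit ball of $\R^{d-1}$. The letter $S$ denotes an auxiliary simple random walk from $0$, with law $\rP$ and expectation $\rE$. For $\tau:\Z^d\to\R$, put $\nabla_w\tau(x):=\tau(x+w)-\tau(x)$. Let $D_n$ be the set of sites within $\ell^1$-distance $n$ of $A_n$, so that $|D_n|\le Cn^d$. The constants $c,C$ may depend on $d,\lambda,A$, and on further quantities only where this is stated.

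\section{Preliminaries}\label{sec:pre}

\subsection{Organization of proof and key propositions}

An \emph{$n$-profile} is a function $\tau:\Z^d\to\{0,\dots,n\}$ that vanishes on $A_n$ and satisfies $\tau(x)\ge n\wedge\min_{y\in A_n}|x-y|_1$. In particular, $\tau=n$ outside $D_n$, so $\nabla_w\tau(x)>0$ is possible only for $x\in D_n$. The function $\tau_n$ is always an $n$-profile. For an $n$-profile $\tau$ and integers $b,p\ge1$, define
\begin{align*}
\kE_{b,p}(\tau)&:=\sum_{x\in\Z^d}\rP\bigl(\nabla_{S_{ib}}\tau(x)>ib\text{ for some }1\le i\le p\bigr),\\
X_\tau(w,H)&:=\sum_{x\in\Z^d}\min\bigl\{(\nabla_w\tau(x)-\mu(w))^+,\,H\bigr\}.
\end{align*}
The \emph{energy} is $\kE_b:=\kE_{b,\infty}$. The quantity $X_\tau$ measures the delays in excess of the time constant, truncated at $H$.

\begin{prop}[Energy bound]\label{energy}
For every $K>0$, with probability at least $1-\exp(-(K-o(1))\sn)$, there is an even integer $b\in[2,2n^{9/10}]$ such that $\lambda\kE_b(\tau_n)\le K\sn$.
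\end{prop}

\begin{prop}[Small delays are negligible]\label{regular}
For every $K>0$, there are $K_1<\infty$ and $\e_n\to0$ such that, with probability at least $1-\exp(-(K-o(1))\sn)$, the profile $\tau=\tau_n$ satisfies
\begin{equation}\label{reg}
X_\tau(w,H)\le(|w|+\sqrt H)\,n^d\bigl(K_1\sqrt{H/n}+\e_n\bigr)\qquad\forall\,w\in\Z^d,\ H\in[\sqrt n,n].
\end{equation}
\end{prop}

The third proposition is deterministic.

\begin{prop}[Cost of a profile]\label{cost}
Fix $K,K_1<\infty$ and $\e_n\to0$. For $n$ in an infinite set, let $\hat\tau_n$ be an $n$-profile that satisfies \eqref{reg} and $\lambda\kE_{b_n}(\hat\tau_n)\le K\sn$, where $b_n=o(n)$ is even. Then the functions $\hat f_n:=\hat\tau_n(\lfloor n\,\cdot\rfloor)/n$ are relatively compact in $\mathcal X$, and every limit point $f$ as $n\to\infty$ satisfies $I(f)\le K$.
\end{prop}

\subsection{Prior estimates on passage times and simple random walks}

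We use the following bounds of Kubota \cite[Section~1 and Proposition~2.4]{Kub}, valid for nontrivial i.i.d.\ initial configurations with finite mean. There are $\beta,C_0>0$ such that, for all $\e>0$, $y\in\Z^d$ and $t\ge C_0|y|_1$,
\begin{align*}
\pp\bigl(|\T(0,y)-\mu(y)|\ge\e\mu(y)\bigm|\eta(0)\ge1\bigr)&\le C(\e)\exp(-c(\e)|y|_1^\beta),\\
\pp\bigl(\T(0,y)\ge t\bigm|\eta(0)\ge1\bigr)&\le C\exp(-ct^\beta).
\end{align*}
Using the second bound when $|y|_1/m$ is small in terms of $\e$, and the first otherwise, we get the following.

\begin{lem}\label{shape}
For every $\e>0$, the quantity
\[\max_{|y|_\infty\le m}\pp\bigl(\eta(0)\ge1,\ |\T(0,y)-\mu(y)|>\e m\bigr)\]
decays faster than any power of $m$.
\end{lem}

We also need standard facts on the walk; see \cite[Chapter~2]{LL}. We have $\rP(\max_{l\le N}|S_l|\ge s\sqrt N)\le Ce^{-cs^2}$. With Donsker's theorem, this gives, for every unit vector $\nu$,
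\begin{equation}\label{max}
\rE\max_{l\le N}S_l\cdot\nu=(1+o(1))\sqrt{2N/(\pi d)} .
\end{equation}
By the local central limit theorem, $\rP(S_N=v)\le CN^{-d/2}$. For each $s>0$ and all large $N$, we also have $\rP(S_N=v)\ge c(s)N^{-d/2}$ whenever $|v|\le s\sqrt N$ and $|v|_1$ has the parity of $N$.

\subsection{Some facts on functions of bounded variation}

Let $f\in\mathcal X$ with $1-f\in BV$, and let $e$ be a unit vector. We use the slicing theorem \cite[Section~3.11]{AFP}. On almost every line parallel to $e$, the precise representative of $f$ has bounded variation. The three parts of its derivative integrate over the lines to the three parts of $Df\cdot e$. Its jumps occur where the line meets $J_f$ and have size $[f]$. For Borel sets $J\subset J_f$,
\begin{equation}\label{slice}
\int_{e^\perp}\sum_{u\in J\cap(y+\R e)}\sqrt{[f](u)}\;dy=\int_J\sqrt{[f]}\,|\nu_f\cdot e|\,d\kH .
\end{equation}

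For $u\in J_f$, the \emph{upper side} of $u$ is the open half-space $\{v:(v-u)\cdot\nu_f(u)>0\}$, and the \emph{lower side} is its complement. Let $f_u$ equal $f^+(u)$ on the upper side and $f^-(u)$ on the lower side.

\begin{lem}\label{cover}
Let $J\subset J_f$ be a Borel set such that the measure $\mathfrak m:=\sqrt{[f]}\,\kH|_J$ is finite, and let $\kappa>0$. There are finitely many disjoint closed balls $B_i$, with centers $u_i\in J$ and radii $r_i\le\kappa$, with the following properties. Writing $m_i:=\omega_{d-1}r_i^{d-1}\sqrt{[f](u_i)}$,
\begin{gather}
\mathfrak m\Bigl(\R^d\setminus\bigcup_iB_i\Bigr)\le\kappa,\qquad\Bigl|\sum_im_i-\mathfrak m(\R^d)\Bigr|\le\kappa,\qquad\sum_i|B_i|\le\kappa,\label{cova}\\
\frac1{r_i}\int_{B_i}|f-f_{u_i}|\,du+\int_{\partial B_i}\sqrt{|f-f_{u_i}|}\,d\kH\le\kappa m_i.\label{covb}
\end{gather}
In the last integral, $f$ is the outer trace.
\end{lem}

\begin{proof}
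The set $J_f$ is countably rectifiable. Hence, for $\mathfrak m$-almost every $u$, we have $\mathfrak m(B(u,r))\sim\omega_{d-1}r^{d-1}\sqrt{[f](u)}$ as $r\to0$ \cite[Theorems~2.83 and~3.78]{AFP}. By the definition of a jump point, $\int_{B(u,r)}|f-f_u|=o(r^d)$. By Fubini's theorem and the Cauchy--Schwarz inequality, \eqref{covb} holds for some arbitrarily small radii. Fix a small $\kappa'>0$. Consider the balls $B$ of radius at most $\kappa$ that satisfy \eqref{covb}, $|B|\le\kappa'\mathfrak m(B)$ and $|m/\mathfrak m(B)-1|\le\kappa'$, where $m$ is defined as $m_i$ is. They form a fine cover of $\mathfrak m$-almost all of $J$. The Vitali--Besicovitch theorem \cite[Theorem~2.19]{AFP} gives the claim.
\end{proof}

\section{Lower bound on the large deviation probability via walls and messengers}\label{sec:low}

In this section the configuration is Poisson. Fix $f$ with $I(f)<\infty$, and let the constants depend on $f$. For the lower bound in Theorem~\ref{main}(ii), it suffices to prove that, for every integer $L\ge3$,
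\begin{equation}\label{lowgoal}
\liminf_{n\to\infty}\frac1{\sn}\log\pp\bigl(\|f_n-f\|_1\le C/L\bigr)\ge-I(f)-C/L .
\end{equation}
We remove the frogs that would cross a jump too early, which keeps the arrival times large. We then add a few frogs, the messengers, that deliver the infection to each small cell on time. Below, the mesh $\ell$ is small in terms of $L$, and $n$ is large in terms of both.

\subsection{Flattening the jump set}
If $A=\{0\}$, let $\tilde f:=f$. Otherwise let $\tilde f:=f(\cdot/(1+\e))$, with $\e\in(0,1)$ so small that the $L^1$ distance to $f$ and the increase of $\int\sqrt{[f]}\,d\kH$ are at most $1/L$. In this case $\tilde f$ vanishes on a neighborhood of $A$.

Apply Lemma~\ref{cover} to $\tilde f$ and its whole jump set, with $\kappa\le L^{-d-3}$. If $A\ne\{0\}$, take $\kappa$ so small that the balls avoid $A$. Let $g:=\tilde f_{u_i}$ on $B_i$, and $g:=\tilde f$ outside the balls. Write $h_i:=[\tilde f](u_i)$, let $\Pi_i$ be the equatorial disc of $B_i$ across which $g$ jumps, and put $J':=J_g\setminus\bigcup_i\Pi_i$. The function $g$ satisfies (A1) and (A2) \cite[Theorem~3.84]{AFP}, and it equals $1$ outside a box that does not depend on $L$. By \eqref{cova} and \eqref{covb},
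\begin{equation}\label{gprop}
\|g-f\|_1\le\frac CL,\qquad\sigma\sum_im_i\le I(f)+\frac CL,\qquad\int_{J'}\sqrt{[g]}\,d\kH\le CL^{-d-3}.
\end{equation}

\subsection{Discretization}
Let $B_i^+$ be the ball with center $u_i$ and radius $r_i+8dL\ell$, and let $\Pi_i^+\supset\Pi_i$ be its equatorial disc. For small $\ell$, these balls are disjoint, and $\mu(v)\le\min_ih_i/L$ whenever $|v|_\infty\le4L\ell$.

Let $\mathbb G:=\mathbf a+\ell\Z^d$, where $\mathbf a$ is uniform in $[0,\ell)^d$. For $p,p'\in\mathbb G$, let $j(p,p')$ be the sum of $[g]$ over $J'\cap[p,p']$. By slicing and (A2), for almost every $\mathbf a$,
\begin{equation}\label{segment}
g(p')-g(p)\le\mu(p'-p)+j(p,p')+\sum_ih_i\mathbf 1\{[p,p']\text{ crosses }\Pi_i\text{ upwards}\}.
\end{equation}
Define
\[
\theta(p):=1\wedge\Bigl(L\max_{|p'-p|_\infty\le4L\ell}j(p,p')\Bigr),\qquad
\osc(u):=\max_{p\in\mathbb G,\ |p-u|_\infty\le4L\ell}|g(p)-g(u)| .
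\]
For $v\in\ell\Z^d$, the mean of $\sum_p\sqrt{j(p,p+v)}$ is at most $\ell^{-d}|v|\int_{J'}\sqrt{[g]}\,d\kH$. This follows from \eqref{slice} and the subadditivity of the square root. The mean of $\int\osc$ is at most $\ell^{-d}\int_{|v|_\infty\le4L\ell}\|g(\cdot+v)-g\|_1\,dv$, which tends to $0$ with $\ell$. By \eqref{gprop} and Markov's inequality, we can fix $\mathbf a$ so that \eqref{segment} holds and
\begin{equation}\label{shift}
\ell^{d-1}\sum_{p\in\mathbb G}\sqrt{\theta(p)}\le\frac CL,\qquad\int\osc(u)\,du\le\frac1L .
\end{equation}

A \emph{cell} is a closed cube of side $\ell$ with corners in $\mathbb G$. For $u\in\R^d$, choose a corner $p(u)$ of a cell containing $u$. If $u\in B_i^+$, we choose $p(u)$ on the same side of $u_i$ as $u$. This is possible because $u$ is a convex combination of the corners. Put $\Phi(u):=g(p(u))$.

\subsection{The strategy and its cost}
For a cell $Q$ with center $u_Q$, let
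\[
s_Q:=\max\Bigl\{\dA(u_Q)+\frac1L,\ \max_{p\in\mathbb G,\ |p-u_Q|_\infty\le3L\ell}g(p)\Bigr\}.
\]
Call $Q$ \emph{discarded} if it lies within distance $\ell$ of the origin or of some $\Pi_i^+$. Call it \emph{seeded} if it is not discarded and $s_Q\le1-1/L$.

To each seeded cell we assign a lattice path of $n$ steps, its \emph{messenger}. If $A\ne\{0\}$, the messenger starts at $\lfloor np\rfloor$, where $p\in\mathbb G$ is an interior point of $A$ with $|p-u_Q|_1\le\dA(u_Q)+1/(2L)$. If $A=\{0\}$, it starts at $0$ and first walks to a corner of the dilated cell that contains $0$. It then follows the rounded edges of the grid $n\mathbb G$ to a corner of $nQ$. For small $\ell$, this takes fewer than $s_Qn$ steps. It waits there, stepping back and forth along a grid edge, and is \emph{released} at its first visit to the corner after time $s_Qn$. Finally it walks straight to the center of $nQ$, visits all of $\Lambda(\lfloor nu_Q\rfloor,\log n)$, and stays in this box.

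Let $W$ consist of the origin and the sites visited by messengers up to their release, where the origin is included only if $A=\{0\}$. We declare the following $n$-step paths \emph{forbidden}:
\begin{itemize}
\item[(F1)] those that start in $W$;
\item[(F2)] for each $i$, those that start in $nB_i^+$ on the lower side of $nu_i$ and reach the upper side within $h_in$ steps;
\item[(F3)] for each $p\in\mathbb G$, those that start in the cube $n(p+[-\ell,\ell]^d)$ and leave it within $\theta(p)n$ steps.
\end{itemize}
Let $\mathcal S_n$ be the event that exactly one frog follows each messenger path, and that no other frog follows a forbidden path.

The numbers of frogs that follow the different $n$-step paths are independent Poisson variables with mean $\lambda(2d)^{-n}$. The number of messengers does not depend on $n$. Hence $\pp(\mathcal S_n)=\exp(-\mathfrak M-O(n))$, where $\mathfrak M$ is the expected number of frogs with a forbidden path.

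The contribution of (F1) to $\mathfrak M$ is $O(n)$. For (F2), fix the increments of the path and let $Y$ be its maximal displacement in the normal direction within $h_in$ steps. The relevant starting sites lie in a cylinder of height $Y$ over $n\Pi_i^+$. Their number is at most $\omega_{d-1}(n(r_i+8dL\ell)+C)^{d-1}(Y+C)$. In the same way, the cube at $p$ contributes at most $C(\ell n)^{d-1}\sqrt{\theta(p)n}$. By \eqref{max}, \eqref{gprop} and \eqref{shift}, for small $\ell$ and large $n$,
\begin{equation}\label{stratcost}
\pp(\mathcal S_n)\ge\exp\bigl(-(I(f)+C/L)\sn\bigr).
\end{equation}

Given $\mathcal S_n$, the configuration is obtained from an unconditioned one, $\omega$, by deleting the frogs with forbidden paths and adding the messengers. By Lemma~\ref{shape} and union bounds, with probability tending to one, $\omega$ has the following properties for all $x,y$ within distance $2n$ of $A_n$:
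\begin{itemize}
\item[(T1)] if $x$ is occupied, then $|\T(x,y)-\mu(y-x)|\le\ell n/(8L)$;
\item[(T2)] the box $\Lambda(x,\log n)$ contains an occupied site;
\item[(T3)] no frog from $x$ moves farther than $n^{2/3}$ in its first $n$ steps.
\end{itemize}
We assume (T1)--(T3) from now on.

\subsection{The arrival times under the strategy}

\begin{lem}\label{notearly}
For every site $y\notin W$, we have $\Phi(y/n)\le(1+C/L)\,\tau_n(y)/n$.
\end{lem}

\begin{proof}
We may assume $\tau_n(y)<n$. Take an optimal chain from $A_n$ to $y$. Let $z$ be the endpoint of its last step made by a messenger, or its first site if there is no such step. We claim that
\begin{equation}\label{start}
\Phi(u)\le\tau_n(z)/n\qquad\text{whenever }|u-z/n|_\infty\le L\ell .
\end{equation}
In the first case $z\notin W$, since the sites of $W$ carry only messengers and $y\notin W$. So the messenger, of a cell $Q$ say, reaches $z$ after its release. Thus $\tau_n(z)\ge s_Qn$, and \eqref{start} follows from the definition of $s_Q$. In the second case $A\neq\{0\}$, and $g$ vanishes near $A$, so \eqref{start} holds for small $\ell$.

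If the rest of the chain stays within $\ell^\infty$-distance $L\ell n$ of $z$, we are done. Otherwise, cut it each time it first reaches distance $L\ell n$ from the previous cut, and attach the remainder to the last piece. By (T3), each piece reaches distance $L\ell n$ from its first site and stays within distance $3L\ell n$ of it. It uses only frogs of $\omega$ whose paths are not forbidden.

Consider a piece from $x$ to $x'$ with duration $sn$, so that $L\ell\le s<1$. Let $p=p(x/n)$ and $p'=p(x'/n)$. Then $|p'-p|_\infty\le4L\ell$. By (T1),
\[\mu(p'-p)\le s+C\ell\le(1+C/L)s.\]
Some step of the piece leaves the cube $n(p+[-\ell,\ell]^d)$. By (F3), $s>\theta(p)$, and hence $j(p,p')\le s/L$.

Suppose that $[p,p']$ crosses $\Pi_i$ upwards. Then the segment lies in $B_i^+$ and the piece lies in $nB_i^+$. By the choice of $p(\cdot)$, the piece starts on the lower side and ends on the upper side. By (F2), $s>h_i$, and so $\mu(p'-p)\le h_i/L\le s/L$. Whether or not there is such a crossing, \eqref{segment} gives
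\[\Phi(x'/n)-\Phi(x/n)\le(1+C/L)s.\]
Sum over the pieces and use \eqref{start}.
\end{proof}

The \emph{core} of a cell consists of its points at distance at least $\ell/L$ from its boundary.

\begin{lem}\label{notlate}
If $Q$ is not discarded, then $f_n\le s_Q+1/L$ on the core of $Q$.
\end{lem}

\begin{proof}
This is trivial unless $Q$ is seeded. By (T3), every deleted frog starts outside $nQ$ or within distance $n^{2/3}$ of its boundary. Let $x\in nQ$ be occupied and at distance at least $3\ell n/(4L)$ from that boundary, and let $\mu(y-x)\le\ell n/(8L)$. By (T1), $\omega$ contains a chain from $x$ to $y$ of duration at most $\ell n/(4L)$. This chain uses no deleted frog.

By (T2), the messenger wakes a frog near the center of $nQ$ by time $(s_Q+C\ell)n$. From there, again by (T2), every site of the dilated core is reached by at most $CL$ chains of the above kind. So it is reached by time $(s_Q+C\ell)n$, which suffices for small $\ell$.
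\end{proof}

Lemma~\ref{notearly} gives $f_n\ge g-\osc-C/L$ outside a set of volume $o(1)$. For $u\in Q$, we have $s_Q\le\max\{g(u)+\osc(u),\dA(u)+2/L\}$. Since $f_n\le1$ and $\dA\wedge1\le f$, Lemma~\ref{notlate} gives $f_n\le\max\{g+\osc,f\}+3/L$ on the cores of the cells that are not discarded. The functions $f_n$ and $f$ equal $1$ outside a fixed box, and these cores cover this box up to a volume $C/L$. By \eqref{gprop} and \eqref{shift}, we get $\|f_n-f\|_1\le C/L$. Together with \eqref{stratcost}, this proves \eqref{lowgoal}. \qed

\section{Upper bound on the large deviation probability}\label{sec:up}

\subsection{Proof of Theorem~\ref{main} assuming Propositions~\ref{energy}--\ref{cost}}
Let $\mathcal G_n(K)$ be the intersection of the events in Propositions~\ref{energy} and~\ref{regular}. Then
\begin{equation}\label{good}
\pp(\mathcal G_n(K)^c)\le\exp(-(K-o(1))\sn).
\end{equation}
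Let $F$ be closed and $0<K<\inf_FI$. If $\{f_n\in F\}$ met $\mathcal G_n(K)$ for infinitely many $n$, Proposition~\ref{cost} would give $f\in F$ with $I(f)\le K$. So the two events are disjoint for large $n$, and (i) follows from \eqref{good}.

It remains to prove the compactness in (ii). Let $I(g_j)\le K$ for all $j$, and let $\e>0$. By the lower bound and \eqref{good}, there are $n_j\uparrow\infty$ such that $\{\|f_{n_j}-g_j\|_1<1/j\}$ meets $\mathcal G_{n_j}(K+\e)$. By Proposition~\ref{cost}, the sequence $(g_j)$ is relatively compact, and $I\le K+\e$ at all its limit points. Let $\e\to0$. \qed

\subsection{Proof of Theorem~\ref{box}}
Replacing $(n,a,a',\xi)$ by $(kn,a/k,a'/k,\xi/k)$ changes neither the event nor $\sqrt\xi\Per(A)\sn$. So we may assume that $t:=\mu_1(a'-a)+\xi<1$.

\emph{Upper bound on the probability.} Let $a''>a'$ be close to $a'$. For large $n$, the event $\Theta_n\ge tn$ implies that $f_n$ lies in the closed set
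\[F:=\{f:f\ge t\text{ almost everywhere outside }[-a'',a'']^d\}.\]
Let $f\in F$ be admissible. Consider a half-line that starts inside $A$ and leaves it through a face, at a right angle. On almost every such half-line, $f$ rises from $0$ to at least $t$ over a length $a''-a$, with slope at most $\mu_1$. Its jumps there add up to at least $\xi'':=t-\mu_1(a''-a)$, so their square roots add up to at least $\sqrt{\xi''}$. The prisms over the $2d$ open faces are disjoint. By \eqref{slice}, $I(f)\ge\sigma\sqrt{\xi''}\Per(A)$. Apply Theorem~\ref{main}(i) and let $a''\downarrow a'$. This gives $\liminf r_n\ge\sigma\sqrt\xi\Per(A)$ for both configurations.

\emph{Lower bound on the probability.} Let $\xi<\xi'<1$ and $N:=\lceil\xi'n\rceil$. Let $E_n$ be the event that all frogs from $A_n$ stay in $A_n$ during their first $N$ steps. Given $E_n$, they walk freely after step $N$. So, with probability tending to one, they stay within distance $n^{2/3}$ of $A_n$ up to step $n$. The other frogs are independent of $E_n$.

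Take a chain of duration less than $n$ from $A_n$ to $\{|y|_\infty\ge a'n\}$. Its last step out of $A_n$ lasts more than $N$ and ends within distance $n^{2/3}$ of $A_n$. By symmetry and convexity, $\mu\ge\mu_1|\cdot|_\infty$. So Lemma~\ref{shape} shows that, with probability tending to one, the rest of every such chain lasts at least $\mu_1(a'-a)n-o(n)$. Hence $\pp(\Theta_n\ge tn\mid E_n)\to1$.

Let $p_x$ be the probability that a walk from $x$ leaves $A_n$ within $N$ steps. For the Poisson configuration, by \eqref{max},
\[
-\log\pp(E_n)=\lambda\sum_{x\in A_n}p_x\le(1+o(1))\,\sigma\sqrt{\xi'}\Per(A)\,\sn .
\]
For the one-frog configuration, $-\log\pp(E_n)=-\sum_x\log(1-p_x)$. Call a face \emph{near} $x$ if it is within distance $\sqrt n\log n$. The sites with no near face contribute $o(1)$. Given the sequence of directions of the steps, the coordinates are independent one-dimensional walks, so $1-p_x\ge cn^{-d/2}$ for all $x\in A_n$. The sites with two or more near faces therefore contribute $O(n^{d-1}\log^3n)$. If $x$ has one near face, at distance $z$, then
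\[1-p_x\ge\pi_z-Ce^{-c\log^2n},\qquad\pi_z:=\rP\Bigl(\max_{l\le N}S_l\cdot\mathbf e_1\le z\Bigr).\]
We have $\pi_z\ge c\min\{1,(z+1)/\sqrt n\}$ and $\pi_z\ge1-Ce^{-cz^2/n}$. By Donsker's theorem and dominated convergence, $-n^{-1/2}\sum_{z\ge0}\log\pi_z\to\mathfrak r\sqrt{\xi'/d}$. Thus $-\log\pp(E_n)\le(1+o(1))\,\mathfrak r\sqrt{\xi'/d}\,\Per(A)\,\sn$. Let $\xi'\downarrow\xi$. \qed

\section{Sparse targets and the energy inequality: Proof of Proposition~\ref{energy}}\label{sec:en}

\begin{lem}\label{expineq}
Let $1\le p\le n$, and let $\mathcal B$ be a set of $m$ positive integers, with $\log n\le m\le n$. Assume that $|ib-i'b'|\ge\log^2n$ for all distinct pairs $(i,b),(i',b')$ in $\{1,\dots,p\}\times\mathcal B$. Then, for large $n$ and all $y>0$,
\[
\pp\Bigl(\lambda\min_{b\in\mathcal B}\kE_{b,p}(\tau_n)\ge y\Bigr)\le\exp\Bigl(-\Bigl(1-\frac C{\log n}\Bigr)y+\frac{Cn^d\log^2n}m\Bigr).
\]
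\end{lem}

\begin{proof}
\emph{Step 1: a fixed set of targets.} Fix $\mathcal W\subset D_n$ and $\psi:\mathcal W\to\{0,\dots,n\}$. Call a path $(x_k)_{k\ge0}$ \emph{$t$-illegal} if $x_k\in\mathcal W$ and $\psi(x_k)>t+k$ for some $k\ge1$. Let $v(x,t)$ be the probability that a walk from $x$ is $t$-illegal, and let $G(x,t)$ be the event that no frog from $x$ has a $t$-illegal path. For both configurations, $\pp(G(x,t))\le e^{-\lambda v(x,t)}$.

Reveal the frogs, with their whole paths, in the order in which their sites are reached. For $t<n$, the set $\{\tau_n=t\}$ is determined by the frogs of $\{\tau_n<t\}$. Given these, the frogs of $\{\tau_n=t\}$ have their original product law. Hence
\[
M_t:=\prod_{x:\,\tau_n(x)<t}\mathbf 1_{G(x,\tau_n(x))}\,e^{\lambda v(x,\tau_n(x))},\qquad0\le t\le n,
\]
is a supermartingale, and $\E M_n\le1$. We always have $\tau_n(x')\le\tau_n(x)+t(x,x')$. So all the indicators equal $1$ on the event that $\tau_n=\psi$ on $\mathcal W$. Also, $v(x,n)=0$. Summing over $\psi$, we obtain
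\begin{equation}\label{fixedW}
\E\exp\bigl(\lambda U_{\mathcal W}-|\mathcal W|\log(n+1)\bigr)\le1,
\end{equation}
where
\[U_{\mathcal W}:=\sum_x\rP\bigl(\exists\,k\ge1:\ x+S_k\in\mathcal W,\ \nabla_{S_k}\tau_n(x)>k\bigr).\]

\emph{Step 2: a random set of targets.} Let $\mathcal W$ contain each site of $D_n$ independently with probability $\rho:=(\log n)/m$. Let $N_x$ be the number of distinct sites of the form $x+S_k$ with $\nabla_{S_k}\tau_n(x)>k$. For such $k$ we have $\tau_n(x)+k<n$, so these sites lie in $D_n$. The average of $U_{\mathcal W}$ over $\mathcal W$ is therefore
\[\bar U:=\sum_x\rE\bigl[1-(1-\rho)^{N_x}\bigr].\]
By \eqref{fixedW} and Jensen's inequality,
\begin{equation}\label{avgW}
\E e^{\lambda\bar U}\le\exp\bigl(\rho|D_n|\log(n+1)\bigr)\le\exp(Cn^d\log^2n/m).
\end{equation}

\emph{Step 3: comparison with the energy.} Fix $\tau_n$ and $x$, and let $\mathcal K:=\{ib:i\le p,\ b\in\mathcal B\}$. For $b\in\mathcal B$, let $k_b$ be the first $k\in\{b,2b,\dots,pb\}$ with $\nabla_{S_k}\tau_n(x)>k$, or $\infty$ if there is none. Let $Y_b$ be the indicator that $k_b<\infty$ and that the walk is not at $S_{k_b}$ at any later time of $\mathcal K$. The sites $x+S_{k_b}$ with $Y_b=1$ are distinct, so $N_x\ge\sum_bY_b$. By the Markov property at $k_b$ and the separation of $\mathcal K$,
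\[
\rE Y_b\ge\rP(k_b<\infty)\Bigl(1-\sum_{l=1}^{n^2}\frac C{l\log^2n}\Bigr)\ge\rP(k_b<\infty)\Bigl(1-\frac C{\log n}\Bigr).
\]
By concavity, $1-(1-\rho)^s\ge(1-(1-\rho)^m)s/m\ge(1-1/n)s/m$ for $0\le s\le m$. Taking $s=\sum_bY_b$ and summing over $x$, we get
\[\bar U\ge\Bigl(1-\frac C{\log n}\Bigr)\frac1m\sum_{b\in\mathcal B}\kE_{b,p}(\tau_n).\]
The lemma follows from \eqref{avgW} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{energy}]
Let $b_0$ and $s$ be the smallest even integers above $n^{9/10}$ and $\log^2n$, respectively. Take $m=\lceil n^{3/5}\rceil$, $p=\lceil n^{1/10}\rceil$ and $\mathcal B=\{b_0+js:0\le j<m\}$. The separation condition holds because $pms=o(b_0)$. For $b\in\mathcal B$ we have $pb\ge n$, so $\kE_{b,p}=\kE_b$. Since $n^d\log^2n/m=o(\sn)$, Lemma~\ref{expineq} with $y=K\sn$ gives the claim.
\end{proof}

\section{Delays on all scales: Proof of Proposition~\ref{regular}}\label{sec:reg}

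In this section the constants may depend on $K$, and $\tau=\tau_n$. The letter $r$ always denotes a power of two. Put
\[
N(r):=\max_{|w|_\infty\le r}\bigl|\{x:\nabla_w\tau(x)>4r^2\}\bigr|,\qquad\Xi(r,H):=\max_{|w|_\infty\le r}X_\tau(w,H).
\]

\subsection{Large increments at a given scale}
We show that, with probability at least $1-\exp(-(K-o(1))\sn)$,
\begin{equation}\label{Nr}
N(r)\le C\bigl(\sn+n^dr^{-2}\log^4n\bigr)\qquad\text{for all }r\le\sqrt n .
\end{equation}
For $r\le\log^2n$, this follows from $N(r)\le|D_n|$. For larger $r$, apply Lemma~\ref{expineq} with $p=1$ to a maximal $\log^2n$-separated set of even integers in $[r^2,2r^2]$, and also to such a set of odd integers. In both cases $m\ge cr^2/\log^2n$. Outside an event of probability $2e^{-K\sn}$, we find an even and an odd $b\in[r^2,2r^2]$ such that $\kE_{b,1}(\tau)$ is bounded by the right side of \eqref{Nr}.

Fix $|w|_\infty\le r$. Let $b$ be the even one of these two integers, and let $b'$ be the one with the parity of $|w|_1$. Let $v\in\Lambda(0,r)$ have even $\ell^1$-norm. If $\nabla_w\tau(x)>4r^2$, then $\nabla_v\tau(x)>b$ or $\nabla_{w-v}\tau(x+v)>b'$. Both $\rP(S_b=v)$ and $\rP(S_{b'}=w-v)$ are at least $cr^{-d}$. Summing over $x$ and averaging over $v$, we get $N(r)\le C(\kE_{b,1}+\kE_{b',1})$, with the maximum taken over the two choices of $b'$. A union bound over $r$ proves \eqref{Nr}.

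\subsection{The initial scale}
Let $R$ be the largest power of two with $R^{d+2}\le n^{1/4}$. Given $\delta_n\in(0,1]$, call $x\in D_n$ \emph{slow} if $\Lambda(x,\log n)$ has no occupied site, or if
\[\T(x',x+w)>\mu(w)+\delta_nR\]
for some occupied $x'\in\Lambda(x,\log n)$ and some $|w|_\infty\le R$. By Lemma~\ref{shape}, we can let $\delta_n\to0$ so slowly that each site is slow with probability at most $R^{-3}$.

Whether $x$ is slow depends only on the frogs of $\Lambda(x,CR)$. So $D_n$ splits into at most $CR^d$ classes, each with at most $Cn^dR^{-d}$ sites, within which these events are independent. If more than $n^dR^{-2}$ sites are slow, then some class has more than $y:=cn^dR^{-d-2}$ slow sites. The mean number in a class is at most $Cy/R$, so this has probability at most $CR^de^{-y}$. Since $y\ge cn^{d-1/4}$, we may assume that at most $n^dR^{-2}$ sites are slow, and that \eqref{Nr} holds.

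Let $x\in D_n$ not be slow, let $x'\in\Lambda(x,\log n)$ be occupied, and let $|w|_\infty\le R$. Then $\tau(x+w)\le\tau(x')+\mu(w)+\delta_nR$. Hence
\[
\min\{(\nabla_w\tau(x)-\mu(w))^+,4R^2\}\le\delta_nR+\sum_{|v|_\infty\le\log n}\min\{(\nabla_v\tau(x))^+,4R^2\}.
\]
For each such $v$, a dyadic decomposition and \eqref{Nr} give
\[
\sum_x\min\{(\nabla_v\tau(x))^+,4R^2\}\le Cn^d\log^2n+\sum_{\log n\le r<R}16r^2N(r)\le Cn^d\log^5n,
\]
where we used $R^2\sn\le n^d$. The slow sites contribute at most $4n^d$. Therefore
\begin{equation}\label{base}
\Xi(R,4R^2)\le Cn^d(\delta_nR+\log^{d+5}n)=o(Rn^d).
\end{equation}

\subsection{Doubling the scale}
If $|w|_\infty\le2r$, we can write $w=w'+w''$ with $|w'|_\infty,|w''|_\infty\le r$ and $\mu(w')+\mu(w'')\le\mu(w)+C$. The function $s\mapsto\min\{s^+,H\}$ is nondecreasing and subadditive, and only $x\in D_n$ contribute to $X_\tau(w,H)$. Thus
\begin{equation}\label{double}
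\Xi(2r,H)\le2\,\Xi(r,H)+Cn^d .
\end{equation}
Raising the truncation level gives $\Xi(r,16r^2)\le\Xi(r,4r^2)+16r^2N(r)$. Put $\chi_r:=\Xi(r,4r^2)/(rn^d)$. By \eqref{double} and \eqref{Nr},
\[
\chi_{2r}\le\chi_r+C\Bigl(\frac r{\sqrt n}+\frac{\log^4n}r\Bigr)\qquad\text{for }R\le r\le\sqrt n .
\]
Summing and using \eqref{base}, we get $\chi_r\le Cr/\sqrt n+o(1)$, uniformly in $R\le r\le\sqrt n$.

Given $H\in[\sqrt n,n]$, choose $r\in[\sqrt H/2,\sqrt H]$. Then $r\ge R$ and $\Xi(r,H)\le rn^d\chi_r$. Given $w$, let $j\ge0$ be minimal with $|w|_\infty\le2^jr$. Iterating \eqref{double}, we obtain
\[
X_\tau(w,H)\le2^jr\,n^d(\chi_r+C/r)\le(2|w|+\sqrt H)\,n^d\bigl(C\sqrt{H/n}+o(1)\bigr).
\]
This is \eqref{reg}. \qed

\section{Compactness and the cost of a jump: Proof of Proposition~\ref{cost}}\label{sec:jump}

In this section the constants may depend on $K$ and $K_1$. We write $\tau=\hat\tau_n$ and $b=b_n$.

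\subsection{Limit points are admissible}
By \eqref{reg} with $H=n$, we have $\sum_x(\nabla_w\tau(x))^+\le C(|w|+\sqrt n)n^d$. Since $\sum_x\nabla_w\tau(x)=0$, the same bound holds for the absolute values. Hence
\[\|\hat f_n(\cdot+z)-\hat f_n\|_1\le C(|z|+n^{-1/2})\qquad\text{for all }z\in\R^d.\]
The functions $1-\hat f_n$ are supported in a fixed box. By the Kolmogorov--Riesz theorem they are relatively compact, and every limit point has bounded variation. From now on, we assume that $\hat f_n\to f$. Condition (A3) follows from the definition of a profile.

Taking $w=\lfloor nz\rfloor$ and $H=hn$ in \eqref{reg}, we find that, for $z\in\R^d$ and $h\in(0,1]$,
\begin{equation}\label{reglim}
\int\min\{(f(u+z)-f(u)-\mu(z))^+,h\}\,du\le K_1|z|\sqrt h .
\end{equation}
Fix a unit vector $e$. For almost every $y\in e^\perp$, the function $G_y(t):=f(y+te)-\mu(e)t$ has locally bounded variation, and it has finitely many jumps of size at least $h/2$. Let $\phi:\R\to[0,1]$ be continuous, with a compact support that avoids these jumps. For small $s>0$, we have $|G_y(t+s)-G_y(t)|\le h$ on this support. Therefore
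\[
\liminf_{s\downarrow0}\frac1s\int\min\{(G_y(t+s)-G_y(t))^+,h\}\,dt\ge\int\phi\,dDG_y .
\]
The supremum of the right side over $\phi$ is at least the mass of the positive part of the non-atomic part of $DG_y$. Integrate over $y$, and use Fatou's lemma, slicing and \eqref{reglim}. For every bounded Borel set $E$, this gives
\[\int_E\nabla f\cdot e\,du+D^cf(E)\cdot e-\mu(e)|E|\le K_1\sqrt h.\]
Let $h\to0$, and apply the result to $e$ and $-e$, for $e$ in a countable dense set. It follows that $D^cf=0$ and that (A2) holds. Thus $f$ is admissible.

It remains to prove that $\sigma\int_{J_f}\sqrt{[f]}\,d\kH\le K$.

\subsection{Choice of a time step}
Fix $h_0\in(0,1)$ and an integer $q\ge5$. Below, the constants $C$ do not depend on $h_0$ or $q$. Put $\delta_2:=h_0^2q^{-6}$ and
\[V_x:=\inf\{l\in\{b,2b,\dots\}:\nabla_{S_l}\tau(x)>l\},\]
so that $\kE_b(\tau)=\sum_x\rP(V_x<\infty)$. For a multiple $k$ of $b$, set
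\[\Delta:=q^2k,\qquad\Delta':=(q^2-q)k .\]
We will round the arrival times to steps of length $\Delta$. The resulting error at $x$ will be
\begin{align*}
\err(x):={}&\rP\bigl(V_x=\infty,\ \nabla_{S_{i\Delta'}}\tau(x)>2k\text{ for some }1\le i<q\bigr)\\
&+\frac1\Delta\,\rE\min\{(\nabla_{S_{\Delta'}}\tau(x))^+,2k\}.
\end{align*}

\begin{lem}\label{step}
There is $\delta_1\in(0,\delta_2)$ with the following property. For all large $n$, there is a multiple $k\in[\delta_1n,\delta_2n]$ of $b$ such that $\sum_{x\in U}\err(x)\le C\sn/q$ for every $U\subset\Z^d$ with $|U|\le\sqrt{\delta_1}\,n^d$.
\end{lem}

\begin{proof}
By the local central limit theorem, there is $C_q$ such that, for all large even $k$ and all even $l\ge k$,
\begin{equation}\label{kernel}
\rP(S_l=v)\le C_q\,\rP(S_k=v)\qquad\text{whenever }|v|\le q^5\sqrt k .
\end{equation}
Choose $\delta_1$ so small that, for large $n$, the interval $[\delta_1n,\delta_2n]$ contains at least $q^2C_q$ numbers of the form $k=2^jb$. For these $k$, the events $\{k<V_x\le2k\}$ are disjoint. So one of them satisfies
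\begin{equation}\label{pigeon}
\sum_x\rP(k<V_x\le2k)\le\frac{\kE_b(\tau)}{q^2C_q}\le\frac{C\sn}{q^2C_q}.
\end{equation}
We fix this $k$. We have $|U|\le\sqrt k\,\sn$, and $\e_n\le\sqrt{k/n}$ for large $n$. So \eqref{reg} with $H=2k$ gives
\begin{equation}\label{local}
\sum_{x\in U}\min\{(\nabla_w\tau(x))^+,2k\}\le C(|w|+\sqrt k)\sqrt k\,\sn\qquad\text{for all }w\in\Z^d.
\end{equation}
As $\rE|S_{\Delta'}|\le q\sqrt k$, the second terms of $\err(x)$ add up to at most $C\sn/q$.

For the first terms, fix $1\le i<q$ and let $Y:=S_{i\Delta'}-S_k$. Note that $2k\le i\Delta'\le q^3k$. By \eqref{local} and the Cauchy--Schwarz and Chebyshev inequalities,
\begin{align*}
\sum_{x\in U}\rP\bigl(\nabla_{S_{i\Delta'}}\tau(x)>2k,\ |Y|>q^5\sqrt k\bigr)
&\le C\sn\,\rE\Bigl[1+\frac{|S_{i\Delta'}|}{\sqrt k};\ |Y|>q^5\sqrt k\Bigr]\\
&\le C\sn/q^2 .
\end{align*}
By the Markov property at time $k$ and \eqref{kernel},
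\begin{align*}
\rP\bigl(V_x>k,\ \nabla_{S_{i\Delta'}}\tau(x)>2k,\ |Y|\le q^5\sqrt k\bigr)
&\le C_q\,\rP\bigl(V_x>k,\ \nabla_{S_{2k}}\tau(x)>2k\bigr)\\
&\le C_q\,\rP(k<V_x\le2k).
\end{align*}
By \eqref{pigeon}, the sum of this over $x$ is at most $C\sn/q^2$. Summing over $i$ completes the proof.
\end{proof}

\subsection{Moving all frogs along one trajectory}
Let $J:=\{u\in J_f:[f](u)\ge h_0\}$. Since $f$ has bounded variation, $\int_J\sqrt{[f]}\,d\kH<\infty$. Apply Lemma~\ref{cover} with $\kappa:=\min\{h_0q^{-3},\sqrt{\delta_1}/2\}$, and take $k$ from Lemma~\ref{step}.

\begin{lem}\label{flow}
For each of the balls $B_i$ and all large $n$,
\[
\sum_{x\in nB_i\cap\Z^d}\bigl(\rP(V_x<\infty)+\err(x)\bigr)\ge\Bigl(1-\frac Cq\Bigr)\sqrt{\frac2{\pi d}}\;m_i\,\sn .
\]
\end{lem}

\begin{proof}
We drop the index $i$. The ball $B$ has center $u$ and radius $r$, and we write $\nu:=\nu_f(u)$ and $h:=[f](u)$. Put
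\[
\alpha:=f^-(u)+\frac{h_0}q,\qquad\alpha':=f^+(u)-\frac{h_0}q,\qquad M:=\Bigl\lfloor\frac{(\alpha'-\alpha)n}\Delta\Bigr\rfloor-1 .
\]
Let $t_0$ be uniform in $[\alpha n,\alpha n+\Delta)$ and independent of $S$. We include $t_0$ in $\rP$. For $0\le j\le M$, define
\[
t_j:=t_0+j\Delta,\qquad\Omega_j:=\{x:\tau(x)\le t_j\},\qquad\gamma_j:=S_{j\Delta'} .
\]
Since $t_M\le\alpha'n<n$, these sets lie in $D_n$. For $x\in\Omega_M$, let $j(x)$ be the first $j$ with $x\in\Omega_j$. We think of a particle that is born at $x$ at stage $j(x)$ and then follows the increments of $\gamma$. Call $x$ \emph{stopped} if
\[
x+\gamma_j-\gamma_{j(x)}\notin\Omega_{j-1}\qquad\text{for some }j(x)<j\le M .
\]

\emph{Step 1: stopped sites carry energy.} We claim that
\begin{equation}\label{stopprob}
\rP(x\text{ is stopped})\le\rP(V_x<\infty)+\err(x).
\end{equation}
Given $t_0$, the index $j(x)$ is deterministic. So the left side is at most the probability that $x\in\Omega_M$ and
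\[\tau(x+S_{l\Delta'})>t_{j(x)}+(l-1)\Delta\qquad\text{for some }l\ge1.\]
Recall that $t_{j(x)}\ge\tau(x)$. If $l\ge q$, then $(l-1)\Delta\ge l\Delta'$, and hence $V_x<\infty$. If $2\le l<q$, then $\nabla_{S_{l\Delta'}}\tau(x)>2k$. If $l=1$, then either $\nabla_{S_{\Delta'}}\tau(x)>2k$, or the interval $[\tau(x),\tau(x+S_{\Delta'}))$ has length at most $2k$ and meets $t_0+\Delta\Z$. Given $S$, the probability of meeting $t_0+\Delta\Z$ is the length divided by $\Delta$. This proves \eqref{stopprob}.

\emph{Step 2: a conservation law.} Let $j^*$ be the first $j\in\{0,\dots,M\}$ that maximizes $\gamma_j\cdot\nu$. For $x\in\Omega_{j^*}$, put $Z_x:=x+\gamma_{j^*}-\gamma_{j(x)}$.

If $x$ is not stopped, then $Z_x\in\Omega_{j^*}$. Moreover, the map $x\mapsto Z_x$ is injective on such sites. Indeed, suppose that $Z_x=Z_{x'}$. If $j(x)=j(x')$, then $x=x'$. If $j(x)<j(x')$, then
\[x+\gamma_{j(x')}-\gamma_{j(x)}=x'\notin\Omega_{j(x')-1},\]
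so $x$ is stopped.

Let $\varphi:\R^d\to[0,1]$ be smooth, supported in the interior of $B$, and equal to $1$ on $B(u,(1-1/q)r)$, with $|\nabla\varphi|\le Cq/r$. By injectivity, the sum of $\varphi(Z_x/n)$ over the sites of $\Omega_{j^*}$ that are not stopped is at most $\sum_{x\in\Omega_{j^*}}\varphi(x/n)$. Therefore
\begin{equation}\label{conserve}
\sum_{x\in\Omega_{j^*}}\bigl(\varphi(Z_x/n)-\varphi(x/n)\bigr)\le\sum_{x\in\Omega_{j^*}\text{ stopped}}\varphi(Z_x/n).
\end{equation}
Let $\Gamma:=\max_{j\le M}|\gamma_j|$. Then $|Z_x-x|\le2\Gamma$, $\rE\Gamma^2\le Cn$, and $\rP(\Gamma>n^{2/3})$ decays faster than any power of $n$. So the mean of the right side of \eqref{conserve} is at most
\begin{equation}\label{rhs}
\sum_{x\in nB\cap\Z^d}\rP(x\text{ is stopped})+o(1).
\end{equation}

\emph{Step 3: the flux.} By Taylor's formula, the left side of \eqref{conserve} equals
\begin{equation}\label{linear}
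\frac1n\sum_{x\in\Omega_{j^*}}\nabla\varphi(x/n)\cdot(Z_x-x),
\end{equation}
up to an error $O(n^{d-2}\Gamma^2)$, whose mean is $o(\sn)$.

Let $\mathcal D$ be the set of sites $x\in nB$ with $|\tau(x)/n-f_u(x/n)|\ge h_0/q$. Since $\hat f_n\to f$, Markov's inequality and \eqref{covb} give, for large $n$,
\[|\mathcal D|\le2\,\frac q{h_0}\,\kappa\,r\,m\,n^d\le2q^{-2}\,r\,m\,n^d .\]
Let $x\in nB\setminus\mathcal D$. If $x$ is on the lower side, then $\tau(x)<t_0$, so $j(x)=0$ and $Z_x-x=\gamma_{j^*}$. If $x$ is on the upper side, then $\tau(x)>t_M$, so $x\notin\Omega_{j^*}$. Let $B^-$ be the lower half of $B$, and let $\Pi$ be its equatorial disc. Then \eqref{linear} equals
\[\frac1n\,\gamma_{j^*}\cdot\sum_{x\in nB^-\cap\Z^d}\nabla\varphi(x/n),\]
up to an error of at most $C(q/r)\,\Gamma|\mathcal D|/n$. The mean of this error is at most $Cm\sn/q$. By the divergence theorem,
\[
\frac1{n^d}\sum_{x\in nB^-\cap\Z^d}\nabla\varphi(x/n)\to\nu\int_\Pi\varphi\,d\kH,\qquad
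\int_\Pi\varphi\,d\kH\ge\Bigl(1-\frac Cq\Bigr)\omega_{d-1}r^{d-1}.
\]

It remains to estimate $\rE[\gamma_{j^*}\cdot\nu]$. We have $\Delta\le h_0^2q^{-4}n$, and hence $(1-4/q)hn\le M\Delta'\le n$. The difference between $\max_{l\le M\Delta'}S_l\cdot\nu$ and $\gamma_{j^*}\cdot\nu$ is at most the largest displacement of $S$ within one of the $M$ stages. By Doob's inequality for fourth moments, its mean is at most $C(M\Delta^2)^{1/4}\le C\sqrt{h_0n}/q$. By \eqref{max}, for large $n$,
\[\rE[\gamma_{j^*}\cdot\nu]\ge\Bigl(1-\frac Cq\Bigr)\sqrt{\frac{2hn}{\pi d}} .\]
Since $m=\omega_{d-1}r^{d-1}\sqrt h$, the mean of the left side of \eqref{conserve} is at least $(1-C/q)\sqrt{2/(\pi d)}\,m\sn$. The lemma now follows from \eqref{rhs} and \eqref{stopprob}.
\end{proof}

\subsection{Conclusion}
By \eqref{cova}, the set $U:=\bigcup_inB_i\cap\Z^d$ has at most $\sqrt{\delta_1}\,n^d$ sites for large $n$. Sum Lemma~\ref{flow} over the disjoint balls and multiply by $\lambda/\sn$. Using Lemma~\ref{step}, the bound $\lambda\kE_b(\tau)\le K\sn$ and \eqref{cova}, we get, for large $q$,
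\[
K+\frac Cq\ge\Bigl(1-\frac Cq\Bigr)\sigma\Bigl(\int_J\sqrt{[f]}\,d\kH-\frac1q\Bigr).
\]
Let $q\to\infty$, and then $h_0\to0$. This gives $I(f)\le K$, and completes the proofs of Proposition~\ref{cost} and of Theorems~\ref{main} and~\ref{box}. \qed

\end{document}
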